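\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\nn}{{\mathbb N}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\link}{{\mathrm{Lk}}}
\newcommand{\st}{{\mathrm{St}}}
\newcommand{\tl}{{\widetilde L}}

\title{Quasi-isometry classification of uncountable families of groups of type $FP$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Leary associated a group $G_L(S)$ to each finite connected flag complex $L$ and each set $S$ of integers. Kropholler, Leary and Soroko found uncountably many quasi-isometry classes among these groups. We determine the classes exactly, for a family of complexes $L$ that realizes every finite, connected, non-simply-connected 2-dimensional homotopy type. If $S$ is not periodic, then $G_L(S)$ and $G_L(T)$ are quasi-isometric only when $T$ is a translate of $\pm S$. We also obtain uncountably many quasi-isometrically rigid groups of type $FP$.
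\end{abstract}

\section{Introduction}

In this article two groups are called commensurable if they have isomorphic subgroups of finite index. Generalizing a construction of Bestvina and Brady~\cite{bb}, Leary~\cite{ufp} defined a finitely generated group $G_L(S)$ for each finite connected flag complex $L$ and each $S\subseteq\zz$. He proved that all of these groups are of type $FP$ if $L$ is acyclic and aspherical. Kropholler, Leary and Soroko~\cite[Theorem~1.1]{kls} showed that for fixed $L$ with $\pi_1(L)\neq1$ they represent $2^{\aleph_0}$ quasi-isometry classes.

The proof in~\cite{kls} applies Bowditch's taut loop length spectrum~\cite{bhb} to very sparse sets~$S$. It was adapted to related groups by Kropholler~\cite{krop}. Minasyan, Osin and Witzel~\cite{mow} recovered the theorem by a Baire category argument, and Vankov~\cite{vankov} has found $2^{\aleph_0}$ pairwise non-quasi-isometric groups $G_L(S)$ with the same profinite completion. These results produce many classes, but they do not say what the classes are. Our purpose is to describe them.

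The {\sl period} of $S\subseteq\zz$ is the integer $m\geq0$ that generates the group $\{p:S+p=S\}$, and $S$ is {\sl aperiodic} if $m=0$. We call $T$ {\sl affinely equivalent} to $S$ if
\[T=uS+c+m\zz\quad\hbox{for some $u,c\in\zz$ with $\gcd(u,m)=1$}.\]
For aperiodic $S$ this means that $T=\pm S+c$. We call a finite connected flag complex $L$, with universal cover $\tl$, {\sl admissible} if the following conditions hold.
\begin{itemize}
\item[(A1)] $L$ has no induced 4-cycle.
\item[(A2)] Every non-maximal simplex of $L$ lies in at least two maximal simplices.
\item[(A3)] In both $L$ and $\tl$, the vertices outside any closed vertex star span a non-empty connected subcomplex.
\item[(A4)] For some $k=k(L)$, all loops of length at most $k$ vanish in $H_1(L;\zz/2)$, and the mod~2 cycle space of the 1-skeleton of each vertex link is spanned by cycles of length at most $k$.
\end{itemize}
Condition (A4) is automatic if $H_1(L;\zz/2)=0$, and so in particular if $L$ is acyclic. We show in Section~\ref{sec:examples} that every finite connected 2-complex is homotopy equivalent to an admissible complex. Every closed 3-manifold has an admissible triangulation.

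\begin{theorem}\label{thm:main}
Let $L$ and $L'$ be admissible and not simply-connected, and let $S,T\subseteq\zz$. Suppose that $L=L'$ or that $S\neq\emptyset$. The following are equivalent.
\begin{enumerate}
\item $G_L(S)$ and $G_{L'}(T)$ are quasi-isometric.
\item $G_L(S)$ and $G_{L'}(T)$ are commensurable.
\item $L\cong L'$, and $T$ is affinely equivalent to $S$.
\end{enumerate}
If $S$ is aperiodic, they are also equivalent to $G_L(S)\cong G_{L'}(T)$.
\end{theorem}

For such $L$, each quasi-isometry class therefore comes from only countably many sets~$S$. This is optimal, since translating $S$ does not change the group. The proof also describes the quasi-isometries, in terms of the CAT(0) cubical complex $X_L^{(S)}$ on which $G_L(S)$ acts.

\begin{theorem}\label{thm:rigid}
Let $L$ and $L'$ be as above and let $S$ be aperiodic. Every quasi-isometry $G_L(S)\rightarrow G_{L'}(T)$ is at bounded distance from one induced by a cubical isomorphism $X_L^{(S)}\rightarrow X_{L'}^{(T)}$ that changes heights by an isometry of $\rr$. The bound depends only on the two groups and the constants of the quasi-isometry.
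\end{theorem}

\begin{corollary}\label{cor:fp}
There is a finite flag 2-complex $L$ such that the groups $G_L(S)$, for $S$ ranging over all infinite sets with $0\in S\subseteq\nn$, are of type $FP$ and pairwise non-quasi-isometric. Any finitely generated group quasi-isometric to one of them is commensurable with it, after factoring out a finite normal subgroup.
\end{corollary}

Unlike the theorem of~\cite{kls}, Theorem~\ref{thm:main} places conditions on $L$. One direction holds without them, but the other does not.

\begin{proposition}\label{prop:comm}
Let $L$ be any finite connected flag complex.
\begin{enumerate}
\item If $T$ is affinely equivalent to $S$, then $G_L(S)$ and $G_L(T)$ are commensurable. If $T=\pm S+c$, they are isomorphic.
\item If $L$ is a bipartite graph, there are sets $S$ and $T$ that are not affinely equivalent, for which $G_L(S)$ and $G_L(T)$ are commensurable.
\end{enumerate}
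\end{proposition}

A hexagon satisfies all of our conditions except (A3), so that condition cannot be omitted. We do not know whether, for fixed $L$, the classification holds as soon as $\pi_1(L)$ is not free. Nor do we know whether each class comes from countably many sets $S$ for every $L$ that is not simply-connected.

The proof of Theorem~\ref{thm:main} rests on a count. A standard flat of $X_L^{(S)}$ that is not maximal has exponentially many parallel copies, and each of them meets the level set on which $G_L(S)$ acts cocompactly. On the other hand, all paths of length $N$ in the level set that turn a given corner can be blocked using $\exp(C\log^2N)$ points. So a quasi-isometry cannot bend such a flat. From this we recover the vertices of $X_L^{(S)}$, and we can tell which of them are branch points. Each 3-dimensional flat then yields permutations $f_1,f_2,f_3$ of $\zz$ with
\begin{equation}\label{eq:three}
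t_1+t_2+t_3\in S\iff f_1(t_1)+f_2(t_2)+f_3(t_3)\in T,
\end{equation}
and this forces affine equivalence.

Several ideas are borrowed. The count is in the spirit of Hume and Sisto's obstruction to coarse embeddings into hyperbolic groups~\cite{hs}, and the blocking sets come from a bisection modelled on~\cite[III.H.1.6]{bh}. Our complex $E$ is an analogue of the extension graph of Kim and Koberda~\cite{kk}. The passage from flats to vertices follows the strategy used for right-angled Artin groups by Bestvina, Kleiner and Sageev~\cite{bks} and by Huang~\cite{huang}.

\section{Background}

Stars are always closed, and we identify a simplex with its set of vertices. If $\Lambda$ is a flag complex, $\Lambda-J$ denotes the full subcomplex on the vertices not in $J$. Conditions (A1) and (A2) pass from $L$ to $\tl$. By (A2), the link of a non-maximal simplex contains two non-adjacent vertices.

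\begin{lemma}\label{lem:adm}
Let $L$ be admissible and let $\Lambda$ be $L$ or $\tl$.
\begin{enumerate}
\item No vertex star of $\Lambda$ contains the star of another vertex.
\item If $x\in J\subseteq\st(x)$, then $\Lambda-J$ is non-empty and connected.
\item Vertex links are connected, and every edge lies in a triangle.
\item For each edge $xy$, the complex $(\link(x)-y)\cup(\link(y)-x)$ is connected.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\st(y)\subseteq\st(x)$ with $y\neq x$, and let $\tau$ be a maximal simplex containing~$y$. Then $x\in\tau$, and $\tau-x$ lies in no other maximal simplex, contrary to (A2). This proves~(1). Thus each vertex of $\link(x)$ has a neighbour outside $\st(x)$, and (2) follows from (A3).

If the simply-connected complex $\tl$ is the union of two connected subcomplexes, their intersection is connected. Apply this to $\st(x)$ and $\tl-x$, and to $\st(x)\cup\st(y)$ and $\tl-\{x,y\}$. This gives the connectivity statements in $\tl$, and hence in $L$. By (1) a vertex link is not a single point, so every edge lies in a triangle.
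\end{proof}

We use the following standard facts about CAT(0) cubical complexes; see~\cite{wise}. Finitely many pairwise intersecting convex subcomplexes have a common vertex (the Helly property). Two disjoint convex subcomplexes are separated by each hyperplane dual to a shortest edge path between them. The vertex of a convex subcomplex $Y$ nearest to a vertex $y$ lies on a shortest edge path from $y$ to each vertex of $Y$. A hyperplane is {\sl adjacent} to a vertex $v$ if it is dual to an edge at $v$. Two hyperplanes adjacent to $v$ that separate $v$ from the same vertex must cross, and if two hyperplanes adjacent to $v$ cross, they do so in a square at $v$. The {\sl hull} of a set is the smallest convex subcomplex containing it.

Next we recall Leary's construction~\cite{ufp}. For a flag complex $\Lambda$, let $A_\Lambda$ be the right-angled Artin group and let $X_\Lambda$ be the universal cover of its Salvetti complex, with vertex set $A_\Lambda$. The homomorphism $A_\Lambda\rightarrow\zz$ sending each generator to 1 has kernel $BB_\Lambda$. It extends to a height function $h:X_\Lambda\rightarrow\rr$ that is affine on cubes. Put $\pi=\pi_1(L)$. The group $G_L(\emptyset)=BB_\tl\rtimes\pi$ acts on $X_\tl$, preserving $h$. Let $\mathcal N_S$ be the subgroup generated by the stabilizers of the vertices whose height lies in $S$. Then
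\[G=G_L(S)=G_L(\emptyset)/\mathcal N_S\qquad\hbox{and}\qquad X=X_L^{(S)}=X_\tl/\mathcal N_S.\]
(In~\cite{ufp} the map $X_\tl\rightarrow X$ is described as a regular branched covering. Its group is generated by stabilizers because $X$ is simply-connected.) The complex $X$ is CAT(0). The link of a vertex $v$ is that of a vertex of $X_L$ if $h(v)\in S$, and that of a vertex of $X_\tl$ otherwise. The group $G$ acts freely away from the vertices, and cocompactly on each level set. Note that $X$ need not be locally finite.

From now until the end of Section~\ref{sec:recover}, $L$ is admissible. A {\sl standard line} in $X$ is the image of the line in $X_\tl$ through a coset $a\langle x\rangle$, where $x$ is a vertex of $\tl$. Each edge lies in exactly one standard line. The star of $x$ maps isomorphically to a full subcomplex of~$L$. Hence $aX_{\st(x)}\cong\rr\times X_{\link(x)}$ maps to $X$ by a local isometry, and so embeds as a convex subcomplex. We call the image $P$, with its distinguished factor $\rr$, a {\sl cylinder}. The hyperplanes of $X$ dual to this factor lie in $P$, and we call them the {\sl walls} of $P$. Each hyperplane is a wall of exactly one cylinder, which we call the {\sl direction} of the edges and standard lines that cross it.

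Let $u_P:X\rightarrow\rr$ be a function that is affine on cubes, is integral on vertices, increases by one along upward edges of direction $P$, and is constant on all other edges. The $\ell^1$-metric on $X$ is
\[d_1(a,b)=\sum_P d_P(a,b),\qquad\hbox{where } d_P(a,b)=|u_P(a)-u_P(b)|.\]

Let $E$ be the flag complex whose vertices are the cylinders, in which $P$ and $Q$ are adjacent if a wall of $P$ crosses a wall of $Q$. In this case the product structure shows that every wall of $P$ crosses every wall of $Q$. A wall of $Q$ meets $P$ if and only if $Q\in\st(P)$. In particular, $u_Q$ is constant on $P$ whenever $Q\notin\st(P)$.

The cylinders containing a vertex $v$ span a full subcomplex $L_v$ of $E$. It is a copy of $L$ if $h(v)\in S$ and a copy of $\tl$ otherwise. If $v$ and $w$ are joined by an edge of direction $P$, then $L_v\cap L_w$ is the star of $P$ in $L_v$. Every simplex $\tau$ of $E$ lies in some $L_v$. The labelling of edges by vertices of $L$ defines a map $E\rightarrow L$ that is injective on simplices and restricts to a covering on each $L_v$. So the simplices containing $\tau$ have the same labels in $L_v$ as in $E$. The intersection of the cylinders in $\tau$ is
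\[X_\tau\cong\rr^\tau\times X_{\link(\tau)},\]
where the link is taken in $L_v$. A {\sl flat of class $\tau$} is a subcomplex $\rr^\tau\times\{t\}$ with $t$ a vertex.

Let $\Gamma$ be the intersection of $h^{-1}(1/2)$ with the 2-skeleton of $X$. This is a graph of bounded valence, whose vertices are the midpoints of the edges from height 0 to height~1. We give its edges length one, so that $d_1\leq d_\Gamma$. Each standard line contains exactly one vertex of $\Gamma$. For $P\in L_v$, write $z(v,P)$ for the vertex on the line through $v$ of direction~$P$. By looking in 2-dimensional flats one sees that
\begin{align}
d_\Gamma(z(v,P),z(v,Q))&\leq|2h(v)-1| &&\hbox{if $P,Q\in L_v$ are adjacent},\label{eq:turn}\\
d_\Gamma(z(v,P),z(w,P))&\leq2d_1(v,w) &&\hbox{if $v,w\in P$}.\label{eq:slide}
\end{align}
The same paths show that for each flat $F$, the graph $F\cap\Gamma$ is connected and its path metric is at most $5d_1$. Lemma~\ref{lem:dist} will show that $\Gamma$ is connected, and hence quasi-isometric to $G$. The hull of a connected subgraph of $\Gamma$ with $N$ vertices meets at most $N$ hyperplanes, so its $d_1$-diameter is at most $N$.

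\section{Blocking paths in the level set}

For a vertex $v$ of $X$ and a point $z\neq v$, define
\[p_v(z)=\{P\in L_v: u_P(z)\neq u_P(v)\}.\]
This set is non-empty. For a subgraph $B$ of $\Gamma$, let $p_v(B)$ be the union of the sets $p_v(z)$ over the vertices $z$ of $B$.

\begin{lemma}\label{lem:proj}
\begin{enumerate}
\item If $B$ is a vertex or an edge of $\Gamma$, then $p_v(B)$ is a simplex.
\item If $Y$ is a cylinder, or a convex subcomplex not containing $v$, then $p_v(Y\cap\Gamma)$ lies in a vertex star of $L_v$.
\item Let $F$ be a flat of class $\kappa$, let $z\notin F$ be a vertex of $\Gamma$, and let $Y$ be a convex subcomplex that contains $z$ and meets $F$. Then $p_w(z)\not\subseteq\kappa$ for some vertex $w$ of $F\cap Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take a square containing $B$ and let $w$ be its vertex farthest from $v$. Then $p_v(B)\subseteq p_v(w)$, and the hyperplanes adjacent to $v$ that separate $v$ from $w$ cross pairwise.

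For (2), if $Y$ is a cylinder containing $v$ we may use the star of $Y$. If $v\notin Y$, then a wall of some $Q\in L_v$ separates $v$ from $Y$. Thus $Q\in p_v(z)$ for all $z\in Y$, and by (1) we may use the star of $Q$.

For (3), the edge with midpoint $z$ has an end $y\notin F$. Let $w$ be the vertex of $F$ nearest to $y$. It lies in $Y$. The first edge of a shortest path from $w$ to $y$ has a direction $R\notin\kappa$. Since $d_R(w,y)\geq1$, we have $R\in p_w(z)$.
\end{proof}

For vertices $a,b$ of $\Gamma$, let $d_v(a,b)$ be the Hausdorff distance between $p_v(a)$ and $p_v(b)$ in the 1-skeleton of $L_v$. We now have a pseudometric $d_\alpha\leq d_\Gamma$ for each $\alpha$ that is either a cylinder or a vertex of $X$. Together they control $d_\Gamma$.

\begin{lemma}\label{lem:dist}
The graph $\Gamma$ is connected. If $d_1(a,b)\leq s$ and $d_v(a,b)\leq s$ for all vertices $v$ of $X$, then $d_\Gamma(a,b)\leq2(s+1)^3$.
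\end{lemma}

\begin{proof}
Take a shortest path from $a$ to $b$ in the 1-skeleton of $X$. Let its vertices be $v_1,\ldots,v_l$, and suppose that it enters $v_i$ in direction $P_{i-1}$ and leaves in direction $P_i$. Then $P_{i-1}\in p_{v_i}(a)$ and $P_i\in p_{v_i}(b)$, so these two are joined in $L_{v_i}$ by a path of length at most $d_{v_i}(a,b)+1$. By~(\ref{eq:turn}), each edge of that path gives a path in $\Gamma$ of length at most $|2h(v_i)-1|\leq2l$. These paths join $z(v_i,P_{i-1})$ to $z(v_i,P_i)=z(v_{i+1},P_i)$, and so together they join $a$ to $b$. Finally $l\leq d_1(a,b)+1$.
\end{proof}

Say that a connected subgraph $B\subseteq\Gamma$ {\sl bends at $(v,P)$} if $p_v(B)$ contains $P$ but is not contained in $\st(P)$.

\begin{lemma}\label{lem:block}
There is a constant $C=C(L)$ with the following property. For each vertex $v$, each $P\in L_v$ and each $N\geq2$, there is a set $\Sigma$ of at most $\exp(C\log^2N)$ vertices of $\Gamma$ that meets every connected subgraph $B$ which bends at $(v,P)$, has at most $N$ vertices, and lies within $d_1$-distance $N$ of $v$.
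\end{lemma}

\begin{proof}
Define a {\sl corner} to be a triple $(w,Q_1,Q_2)$ in which $w$ is a vertex with $d_1(v,w)\leq2N$, and $Q_1,Q_2$ are at distance two in $L_w$. By (A1), the common neighbours of $Q_1$ and $Q_2$ in $L_w$ form a simplex $\kappa$. The {\sl flat of the corner} is the flat $F$ of class $\kappa$ through $w$.

If $w'$ is any vertex of $F$, then $Q_i\in L_{w'}$ and $u_{Q_i}(w')=u_{Q_i}(w)$. The common neighbours of $Q_1$ and $Q_2$ in $L_{w'}$ form a simplex $\kappa'\supseteq\kappa$. The flat of class $\kappa'$ through $w'$ contains $w$, and so $\kappa'=\kappa$.

The {\sl successors} of the corner are the corners $(w',Q_1',Q_2')$ with $w'\in F$ and $Q_1'\in\{Q_1,Q_2\}$. Flats have polynomial growth and $\tl$ has bounded valence, so the number of successors is bounded by a polynomial in $N$. Consider all corners that can be reached from one of the form $(v,P,Q)$ by passing to a successor at most $\lceil\log_2N\rceil$ times. Let $\Sigma$ consist of the vertices of $\Gamma$ that lie in their flats and within $d_1$-distance $N$ of $v$. This set satisfies the stated bound.

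Say that an edge path from $a$ to $b$ {\sl turns} the corner $(w,Q_1,Q_2)$ if $Q_1\in p_w(a)$ and $Q_2\in p_w(b)$. By Lemma~\ref{lem:proj}(1) such a path has length at least two. The same lemma shows that the projection of a connected subgraph is connected. So if $d_1(v,w)\leq2N$, a subgraph that bends at $(w,Q_1)$ contains an embedded path that turns some corner $(w,Q_1,Q_2)$.

Now let $B$ be as in the statement, and suppose that $B$ misses $\Sigma$. The hull $Y$ of $B\cup\{v\}$ has $d_1$-diameter at most $2N$. Suppose that a path of length $l$ in $B$ turns one of the corners $(w,Q_1,Q_2)$ used to define $\Sigma$, with $w\in Y$. A middle vertex $z$ of the path does not lie in the flat $F$ of this corner. By Lemma~\ref{lem:proj}(3) there are $w'\in F\cap Y$ and $R\in p_{w'}(z)-\kappa$. For $i=1$ or $i=2$ we have $R\notin\st(Q_i)$, and so one half of the path bends at $(w',Q_i)$. Hence some path in $B$ of length at most $\lceil l/2\rceil$ turns a successor whose vertex lies in $Y$.

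We start from a path of length less than $N$. After at most $\lceil\log_2N\rceil$ steps we obtain a path of length at most one that turns a corner, which is impossible.
\end{proof}

\section{Images of flats}

Let $L'$ be a second admissible complex, let $T\subseteq\zz$, and define $X'$, $E'$, $\Gamma'$ from $L'$ and $T$. Fix a quasi-isometry $\phi:\Gamma\rightarrow\Gamma'$ with quasi-inverse $\psi$. We may assume that both maps take vertices to vertices and edges to edge paths of bounded length. The letter $C$ denotes positive constants that depend only on $L$, $L'$ and the constants of $\phi$ and $\psi$. Distances are measured in $\Gamma$ or $\Gamma'$ unless we say otherwise.

For a finite subgraph $B$ of either graph, let $D_r(B)$ be the set of those cylinders and vertices $\alpha$ for which $d_\alpha(a,b)>r$ for some vertices $a,b$ of $B$.

\begin{proposition}\label{prop:local}
The following holds for all $r\geq C$. Let $F\subseteq X$ be a flat whose class is not maximal, let $B$ be a connected subgraph of $F\cap\Gamma$ with at most $\exp(r^{1/3})$ vertices, and put $D=D_r(\phi B)$.
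\begin{enumerate}
\item Either $D$ is empty, or $D$ consists of a single vertex of the hull of $\phi B$, or $D$ is a non-maximal simplex of $E'$.
\item For vertices $a,b$ of $\phi B$ we have $d_{\Gamma'}(a,b)\leq C(r+\max_{\alpha\in D}d_\alpha(a,b))^3$, where an empty maximum is zero.
\item If $D$ is a non-empty simplex of $E'$, then $\phi B$ lies within distance $r^4$ of $F'\cap\Gamma'$ for some flat $F'$ of class $D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\beta=\phi B$, let $Y$ be its hull, and put $N=\exp(2r^{1/3})$. Write $F=\rr^\tau\times\{t_0\}\subseteq X_\tau$. The link of $\tau$ has two non-adjacent vertices, so $X_{\link(\tau)}$ contains a 4-valent tree through~$t_0$. For each vertex $t$ of this tree, move $B$ to $\rr^\tau\times\{t\}$ and restore its height by translating the first coordinate. The resulting subgraphs $B_t\subseteq\Gamma$ are disjoint, and adjacent values of $t$ give subgraphs at Hausdorff distance at most 10.

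Hence at least $3^{r/C}$ of the connected graphs $\phi B_t$ are within Hausdorff distance $r/4$ of~$\beta$. We call these the {\sl companions} of $\beta$. Each has at most $C\exp(r^{1/3})$ vertices, and each vertex of $\Gamma'$ lies in at most $C$ of them. The sets given by Lemma~\ref{lem:block} have size at most $\exp(Cr^{2/3})$. For large $r$ we conclude:
\begin{itemize}
\item[$(*)$] Given at most $\exp(r^{1/2})$ vertices of $\Gamma'$, and at most $\exp(r^{1/2})$ pairs $(v,P)$ with $d_1(v,Y)\leq N/2$, some companion avoids all these vertices and bends at none of these pairs.
\end{itemize}

Call a hyperplane {\sl deep} if on each side of it there is a vertex of $\beta$ at $d_1$-distance more than $r/4$ from it. Every companion has vertices on both sides of every deep hyperplane. Let $\delta$ be the set of cylinders that have a deep wall. Every cylinder in $D$ belongs to $\delta$.

We claim that the members of $\delta$ are pairwise adjacent. If not, there are two disjoint deep hyperplanes that are walls of distinct cylinders $P$ and $Q$. Choose them to be separated by as few hyperplanes as possible. Any hyperplane separating them would be deep and could replace one of them, so there is none. Their carriers therefore meet, and by the Helly property both hyperplanes are adjacent to some vertex $v\in Y$. Since $P$ and $Q$ have disjoint walls, they are not adjacent. Neither $u_P$ nor $u_Q$ is constant on any companion, so every companion bends at $(v,P)$. This contradicts~$(*)$.

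Next suppose that $\delta$ is a maximal simplex. Then $X'_\delta$ is a flat, and it meets $Y$ by the Helly property. The part of this flat within $d_1$-distance $N/2$ of $Y$ contains at most $N^C$ vertices of $X'$ or $\Gamma'$. By $(*)$, some companion $\beta'$ has no vertex in $X'_\delta$, and bends at no pair $(w,P)$ with $w$ in this part and $P\in\delta$. Let $z$ be a vertex of $\beta'$. Apply Lemma~\ref{lem:proj}(3) to the hull of $\beta\cup\beta'$, whose $d_1$-diameter is at most $N/2$. We obtain a vertex $w$ in this part of the flat and some $R\in p_w(z)-\delta$. By maximality, $R\notin\st(P)$ for some $P\in\delta$. Since $u_P$ is not constant on $\beta'$, this companion bends at $(w,P)$, a contradiction. So $\delta$ is empty or is a non-maximal simplex.

Now suppose that $D$ contains a vertex $v$. By Lemma~\ref{lem:proj}(2), $v\in Y$. Every companion $\beta'$ has $d_v$-diameter more than $r/2$, so $p_v(\beta')$ lies in no star. If $D$ has a second element $\alpha$, then there is a hyperplane $H$ that separates $v$ from a vertex of each companion. Indeed, if $\alpha$ is a cylinder we take a deep wall of $\alpha$. If $\alpha$ is a vertex $w$, we take $H$ adjacent to $w$ and separating $w$ from $v$. This is a wall of some $Q$, and since $p_w(\beta')\not\subseteq\st(Q)$, each companion has a vertex $z$ with $u_Q(z)=u_Q(w)$.

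Choose a hyperplane adjacent to $v$ that either equals $H$ or separates $v$ from $H$, and let it be a wall of $P$. Then $P\in p_v(\beta')$ for every companion, and so every companion bends at $(v,P)$. This contradiction to $(*)$ proves (1).

Let $a,b$ be vertices of $\beta$. A hyperplane that separates them and is not deep lies within $d_1$-distance $r/4$ of $a$ or of $b$. If two hyperplanes separating $a$ from $b$ are disjoint, their distances from $a$ differ by at least one, and likewise for $b$. Since at most $\dim X'$ hyperplanes can cross pairwise, at most $Cr$ of the separating hyperplanes fail to be deep. Each member of $\delta-D$ contributes at most $r$ to $d_1(a,b)$. Hence
\begin{equation}\label{eq:sum}
\sum_{P\notin D}d_P(a,b)\leq Cr,
\end{equation}
and (2) follows from Lemma~\ref{lem:dist}.

For (3), choose for each $P\in D$ two vertices of $\beta$ separated by a wall of $P$, and let $W$ be the set of chosen vertices. By the Helly property, the hull of $W$ contains a vertex $y$ of~$X'_D$. Let $F'$ be the flat of class $D$ through $y$, and let $a$ be a vertex of $\beta$. For every cylinder~$P$,
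\[\lfloor\min\nolimits_W u_P\rfloor\leq u_P(y)\leq\lceil\max\nolimits_W u_P\rceil,\]
and the rounding matters for at most $|W|$ cylinders. So (\ref{eq:sum}) gives
\[d_1(a,F')=\sum_{P\notin D}d_P(a,y)\leq Cr.\]
As $h$ is 1-Lipschitz for $d_1$, there is a vertex $c$ of $F'\cap\Gamma'$ with $d_1(a,c)\leq Cr$. Any $P\in D$ contains both $c$ and a vertex of $\beta$. Since $D$ contains no vertex of $X'$, Lemma~\ref{lem:proj}(2) gives $d_v(a,c)\leq r+2$ for all $v$. By Lemma~\ref{lem:dist}, $d_{\Gamma'}(a,c)\leq Cr^3\leq r^4$.
\end{proof}

\begin{proposition}\label{prop:edges}
There is a bijection $\Phi$ from the edges of $E$ to the edges of $E'$ such that three edges form a triangle if and only if their images do. If a vertex $z$ of $\Gamma$ lies in a flat of class $e$, then $\phi(z)$ is within distance $C$ of $X'_{\Phi(e)}\cap\Gamma'$.
\end{proposition}

\begin{proof}
Fix an integer $r$ that is large compared with the constants $C$ in this proof, and put $n=r^{100}$. All the subgraphs below have at most $n^C$ vertices, so they are small enough for Proposition~\ref{prop:local}.

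Let $v$ be a vertex of height $n$ and let $e=PQ$ be an edge of $L_v$. The {\sl segment} $\sigma(v,e)$ of class $e$ is the path of length $2n-1$ from $z(v,P)$ to $z(v,Q)$ in the flat of class $e$ through~$v$. It is a geodesic of $\Gamma$. By Lemma~\ref{lem:adm}(3), $e$ is not maximal. For a segment $\sigma$ with ends $a,b$, write $|\sigma|_\alpha=d_\alpha(\phi a,\phi b)$. Proposition~\ref{prop:local}(2) shows that
\begin{equation}\label{eq:large}
|\sigma|_\alpha>r^{30}\quad\hbox{for some }\alpha\in D_r(\phi\sigma).
\end{equation}
Any two vertices of height $n$ in $X_e$ are joined by a sequence of such vertices with steps of $d_1$-length two. By~(\ref{eq:slide}), any two segments of class $e$ are therefore joined by a {\sl chain} of segments of class $e$, in which each $|\sigma|_\alpha$ changes by at most $C$ at each step.

{\sl Step 1: no set $D_r(\phi\sigma)$ is a vertex.} Suppose that $D_r(\phi\sigma)=\{w\}$ for a vertex $w$ of $X'$. Then $|\sigma|_w>r^{30}$. For the next segment $\sigma'$ of a chain we have $w\in D_r(\phi\sigma')$, and hence $D_r(\phi\sigma')=\{w\}$. By induction this holds for all segments of the same class as $\sigma$.

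Now let $e_1,e_2,e_3$ be the edges of a triangle of $E$, and suppose that segments of class $e_1$ give the set $\{w\}$. Choose $v$ of height $n$ with this triangle in $L_v$. The segments $\sigma_i=\sigma(v,e_i)$ form a triangle in $\Gamma$. By the triangle inequality we may assume that $|\sigma_2|_w>r$, so that $D_r(\phi\sigma_2)=\{w\}$. Then $|\sigma_3|_\alpha\leq2r$ for all $\alpha\neq w$, and so $D_r(\phi\sigma_3)=\{w\}$ by~(\ref{eq:large}).

Any two edges of $E$ are joined by a sequence of triangles in which consecutive terms share an edge. This holds within each $L_v$ by Lemma~\ref{lem:adm}(3), and the complexes $L_v$ for adjacent vertices $v$ have an edge in common. So $w$ lies in the hull of $\phi\sigma$ for every segment~$\sigma$. Every vertex of $\Gamma$ is an end of a segment. It follows that $\phi\Gamma$, and hence $\Gamma'$, is bounded for $d_1$. This is false, since $\Gamma'$ contains a line in each 2-dimensional flat.

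{\sl Step 2: each set $D_r(\phi\sigma)$ is an edge.} Let $\sigma=\sigma(v,e)$ and $D=D_r(\phi\sigma)$. We now know that $D$ is a non-maximal simplex. Take $F'$ as in Proposition~\ref{prop:local}(3), and let $B'$ be a ball of radius $n^2$ in the graph $F'\cap\Gamma'$, centred within $r^4$ of $\phi\sigma$. We claim that
\begin{equation}\label{eq:back}
D_{r^5}(\psi B')=e.
\end{equation}
The left side contains $e$, because $\sigma$ lies within $Cr^4$ of $\psi B'$.

Choose a simplex of $L_v$ of largest dimension among those containing $e$, and let $\mu$ be one of its codimension-one faces containing $e$. Then $\mu$ is not maximal, but every simplex of $E$ properly containing $\mu$ is maximal. Let $B_\mu$ be the union of the segments $\sigma(v,f)$ over the edges $f$ of $\mu$. The set $D_r(\phi B_\mu)$ contains $D$, so it too is a non-maximal simplex. Let $F'_\mu$ be the flat given by Proposition~\ref{prop:local}(3), and let $B'_\mu$ be a ball of radius $n^3$ in $F'_\mu\cap\Gamma'$, centred within $r^4$ of $\phi\sigma$.

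The graph $B_\mu$ lies within $Cr^4$ of $\psi B'_\mu$, so $D_r(\psi B'_\mu)\supseteq\mu$. Equality holds, by Proposition~\ref{prop:local}(1) applied to $\psi$. The flat $F'_\mu$ contains a flat of class $D$ at $d_1$-distance at most $Cr^4$ from $F'$, and so by~(\ref{eq:slide}), $B'$ lies within $Cr^4$ of $B'_\mu$. Hence $D_{r^5}(\psi B')\subseteq\mu$. The intersection of the faces $\mu$ is $e$, which proves~(\ref{eq:back}).

By Proposition~\ref{prop:local}(3), applied to $\psi$ and $r^5$, the graph $\psi B'$ lies within $r^{20}$ of a geodesic of length at most $Cn^2$. If $|D|\geq3$, then $B'$ contains at least $n^4/(Cr^{42})$ vertices at mutual distances at least $r^{21}$. Their images are more than $2r^{20}$ apart, so they are close to distinct vertices of this geodesic. This gives $n^2\leq Cr^{42}$, which is false. If $|D|=1$ then $F'\cap\Gamma'$ is a point, which is also impossible. So $D$ is an edge.

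{\sl Step 3: the bijection.} The ends of $\phi\sigma$ are within $r^4$ of the line $F'\cap\Gamma'$, so $|\sigma|_P\geq n/C$ for both $P\in D$. Moving along a chain, we see that $D$ depends only on $e$, and we define $\Phi(e)=D$. Define $\Psi$ in the same way from $\psi$. The ball $B'$ contains a segment of class~$\Phi(e)$. Both members of $\Psi\Phi(e)$ therefore belong to $D_{r^5}(\psi B')$, and so $\Psi\Phi(e)=e$ by~(\ref{eq:back}). By symmetry, $\Phi$ and $\Psi$ are inverse bijections.

Suppose that $e_1,e_2,e_3$ form a triangle, and take segments $\sigma_i$ as in Step~1. By the triangle inequality, each end of each $\Phi(e_i)$ is an end of one of the other two. Three distinct edges with this property form a triangle. The same applies to $\Psi$. The last assertion holds because every vertex of $\Gamma$ in a flat of class $e$ is an end of a segment of class $e$.
\end{proof}

\section{Recovering the set $S$}\label{sec:recover}

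We keep the notation of the previous section. The first task is to show that $\Phi$ comes from a map of vertices. This is a variant of Whitney's theorem on 2-isomorphic graphs~\cite{whitney}, and it is the only place where we need (A4).

\begin{lemma}\label{lem:cycles}
The complex $E$ has no induced 4-cycle, and every cycle in $E$ of length at most $k(L)$ vanishes in $H_1(E;\zz/2)$.
\end{lemma}

\begin{proof}
Suppose that $P_1,P_2,P_3,P_4$ is an induced cycle. If $P_1\cap P_3=\emptyset$, let $Q$ be the direction of the first edge of a shortest path from $P_1$ to $P_3$. The dual wall misses $P_1$, and it meets $P_2$ and $P_4$ since they meet both $P_1$ and $P_3$. So $P_1,P_2,Q,P_4$ is an induced cycle, and $Q$ meets $P_1$. Thus we may assume that $P_1$ meets $P_3$, and likewise that $P_2$ meets $P_4$. By the Helly property the cycle lies in some $L_v$, contrary to (A1).

Now let $\gamma$ be a shortest cycle that does not vanish in $H_1(E;\zz/2)$, if there is one. It is induced. Suppose that two of its cylinders are disjoint, and separate them by a wall of some $Q$. Neither of the two is in $\st(Q)$, but each of the arcs of $\gamma$ between them has an interior vertex in $\st(Q)$. These vertices $R_1,R_2$ are not adjacent, so both differ from $Q$. Since $E$ has no induced 4-cycle, both arcs of $\gamma$ from $R_1$ to $R_2$ have length at least three. The path $R_1QR_2$ then splits $\gamma$ into two shorter loops, a contradiction. So $\gamma$ lies in some $L_v$ by the Helly property. As $\tl$ is simply-connected, (A4) shows that $\gamma$ is longer than $k(L)$.
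\end{proof}

\begin{lemma}\label{lem:whitney}
The bijection $\Phi$ is induced by a simplicial isomorphism $\Phi:E\rightarrow E'$.
\end{lemma}

\begin{proof}
On each triangle $\Delta$, the map $\Phi$ is induced by a unique bijection of vertices $\Phi_\Delta$. Say that two triangles with a common edge {\sl agree} if their bijections coincide on that edge. This happens if and only if the image triangles agree for $\Phi^{-1}$. To show that it always happens, we may therefore assume that $k(L)\leq k(L')$.

Fix $v$ and $P\in L_v$, and take links in $L_v$. Let $Q_1,\ldots,Q_j$ be a cycle in $\link(P)$ with $j\leq k(L)$, and let $P'_i$ be the image of $P$ under the bijection for the triangle $PQ_iQ_{i+1}$. Both $P'_{i-1}$ and $P'_i$ are ends of $\Phi(PQ_i)$. They differ exactly when the two triangles on $PQ_i$ disagree. The edges $\Phi(PQ_i)$ for which this happens thus form a mod~2 cycle with at most $k(L')$ edges. By Lemma~\ref{lem:cycles} it is a sum of boundaries of triangles, and hence so is its preimage. But a non-empty set of edges at $P$ is not a mod~2 cycle. So consecutive triangles $PQ_iQ_{i+1}$ agree.

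Fix a triangle $\Delta$ on an edge $PQ$ of $L_v$. Mark those edges $QR$ of $\link(P)$ for which $PQR$ disagrees with $\Delta$. We have shown that each cycle of length at most $k(L)$ in $\link(P)$ has an even number of marked edges. By (A4) the same holds for every cycle. Hence $PQR_1$ and $PQR_2$ agree whenever $R_1$ and $R_2$ are joined by a path in $\link(P)-Q$. The same is true for paths in $\link(Q)-P$. By Lemma~\ref{lem:adm}(4), all triangles of $L_v$ on the edge $PQ$ agree.

As $\link(P)$ is connected, $\Phi_\Delta(P)$ is the same for all triangles $\Delta$ of $L_v$ containing $P$. If $v$ and $w$ are adjacent vertices of the cylinder $P$, then $L_v\cap L_w$ contains such a triangle. So $\Phi_\Delta(P)$ depends only on $P$. In particular any two triangles with a common edge agree. The argument of this paragraph now applies to $\Phi^{-1}$ as well, and gives the inverse map of vertices.
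\end{proof}

The next proof adapts an argument of Huang~\cite{huang} for right-angled Artin groups.

\begin{proposition}\label{prop:vertices}
There is a bijection $v\mapsto v'$ from the vertices of $X$ to those of $X'$ such that $\Phi(L_v)=L'_{v'}$. It takes the vertex set of each standard line of direction $P$ onto that of a standard line of direction $\Phi(P)$.
\end{proposition}

\begin{proof}
We first show that $L_v-\st(Q)$ is non-empty and connected for every vertex $Q$ of~$E$. For $Q\in L_v$ this is (A3). Otherwise a wall of some $P\in L_v$ separates $v$ from $Q$, and $P\notin\st(Q)$. Every member of $L_v\cap\st(Q)$ meets this wall, and so lies in $\st(P)\cap\st(Q)$. By Lemma~\ref{lem:cycles}, $L_v\cap\st(Q)$ is empty or a simplex, and Lemma~\ref{lem:adm}(2) gives the claim.

The complex $K=\Phi(L_v)$ has the same property in $E'$. For each vertex $Q$ of $E'$, the function $u_Q$ is constant on every cylinder in $K-\st(Q)$. Adjacent cylinders intersect, so these constants are equal. Therefore no hyperplane separates two members of $K$, and any finitely many members have a common vertex.

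Take a maximal simplex $\tau$ of $K$, and for each $P\in\tau$ take a member of $K-\st(P)$. The intersection of these finitely many cylinders lies in the flat $X'_\tau$, and every coordinate of this flat is constant on it. So it is a single vertex $v'$, which must then lie in all members of~$K$. Thus $v'$ is the unique vertex with $\Phi(L_v)\subseteq L'_{v'}$. The same argument applies to $\Phi^{-1}$ and to the identity maps of $E$ and $E'$. It follows that $v\mapsto v'$ is a bijection and that $\Phi(L_v)=L'_{v'}$.

For the last assertion, it suffices to show that the standard line through $v$ of direction $P$ is the intersection of the cylinders in the star of $P$ in $L_v$. This intersection is connected and contains the line. An edge of the intersection that left the line would have a direction $R\neq P$ in $L_v$ whose star contains that of $P$. This is excluded by Lemma~\ref{lem:adm}(1).
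\end{proof}

\begin{proof} (Theorem~\ref{thm:main}).
Clearly (2) implies (1). By Proposition~\ref{prop:comm}, which is proved in the next section, (3) implies (2), and (3) implies isomorphism when $S$ is aperiodic. Assume~(1). We have $h(v)\in S$ if and only if $L_v$ is not simply-connected. So Proposition~\ref{prop:vertices} shows that $h(v)\in S$ if and only if $h(v')\in T$. If $S\neq\emptyset$, it also shows that $L\cong L'$.

Let $F$ be a flat whose class is a triangle. The map $v\mapsto v'$ takes the vertices of $F$ onto those of a flat $F'$, matching up the three families of standard lines. Identify both vertex sets with $\zz^3$ so that height is the sum of the coordinates. The map is then a product of three permutations $f_1,f_2,f_3$ of $\zz$, and these satisfy~(\ref{eq:three}). Equivalently,
\[f_3(S-t_1-t_2)=T-f_1(t_1)-f_2(t_2)\qquad\hbox{for all $t_1,t_2$}.\]
Let $m$ and $m'$ be the periods of $S$ and $T$. Translates of $S$ correspond to elements of $\zz/m\zz$, and translates of $T$ to elements of $\zz/m'\zz$. So the formula $g(t_1+t_2)=f_1(t_1)+f_2(t_2)$ defines a bijection $g:\zz/m\zz\rightarrow\zz/m'\zz$, and $m=m'$. Moreover
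\[g(s+t)+g(0)=f_1(s)+f_2(t)+f_1(0)+f_2(0)=g(s)+g(t).\]
Hence $g(t)=ut+g(0)$ for a unit $u$ of $\zz/m\zz$. Finally $t\in S$ if and only if $g(t)+f_3(0)\in T$, so $T$ is affinely equivalent to $S$.
\end{proof}

\begin{proof} (Theorem~\ref{thm:rigid}).
If $m=0$, the previous proof shows that $f_1$ and $f_2$ are affine with the same slope $\pm1$, and by symmetry so is $f_3$. Since each $L_v$ is connected and each of its edges lies in a triangle, all standard lines through $v$ are mapped with the same slope. As $X$ is connected, the slope does not depend on $v$. So $v\mapsto v'$ extends to a cubical isomorphism, with $h(v')=\pm h(v)+c$ and $T=\pm S+c$. It matches up the standard lines, and so induces a bijection $z\mapsto z'$ between the vertices of $\Gamma$ and $\Gamma'$.

Let $\mathcal Q$ be the finite set of cylinders containing $z'$. Their intersection is the standard line through $z'$. By Proposition~\ref{prop:edges}, $\phi(z)$ lies in the set $W(z')$ of vertices that are within distance $C$ of $Q\cap\Gamma'$ for every $Q\in\mathcal Q$. Suppose that $W(z')$ is infinite. Then for some vertex $y$ it contains $gy$ for infinitely many $g\in G_{L'}(T)$. Only finitely many cylinders meet a given ball in $\Gamma'$, so two of these $g$ give the same tuple $(g^{-1}Q)_{Q\in\mathcal Q}$. Some non-identity element then preserves each $Q\in\mathcal Q$, and so fixes $z'$, which is impossible. Thus $W(z')$ is finite. There are finitely many orbits of vertices $z'$, so the distance from $\phi(z)$ to $z'$ is bounded as claimed.
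\end{proof}

\section{Commensurable groups $G_L(S)$}

In this section $L$ is any finite connected flag complex. The construction in the next lemma is similar to those used to compare graph products in~\cite{js}.

\begin{lemma}\label{lem:colour}
Colour the vertices of $L$ with colours $1,\ldots,q$, so that adjacent vertices have different colours. Let $m\geq1$, and let $f_1,\ldots,f_q$ be permutations of $\zz$ with $f_i(0)=0$ and $f_i(t+m)=f_i(t)+m$. Suppose that $\sum t_i\in S$ if and only if $\sum f_i(t_i)\in T$. Then $G_L(S)$ and $G_L(T)$ are commensurable.
\end{lemma}

\begin{proof}
Lift the colouring to $\tl$, and let $\chi:A_\tl\rightarrow\zz^q$ record the exponent sum of each colour. Define a map $\Theta:A_\tl\rightarrow A_\tl$ by $\Theta(1)=1$ and
\[\Theta(ax^s)=\Theta(a)\,x^{f_i(\chi_i(a)+s)-f_i(\chi_i(a))}\qquad\hbox{for $x$ of colour $i$}.\]
This is well defined, because distinct commuting generators have different colours. We have $\chi_i\Theta=f_i\chi_i$, so the same construction for the $f_i^{-1}$ gives an inverse to $\Theta$. Also $\Theta$ commutes with the action of $\pi$.

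Let $H=\chi^{-1}(m\zz^q)$. For $b\in H$ we have $\chi\Theta(b)=\chi(b)$, and $\Theta(ba)=\Theta(b)\Theta(a)$ for all $a$. Hence $\theta(b,\gamma)=(\Theta(b),\gamma)$ defines an automorphism of the finite-index subgroup $G_0=(H\cap BB_\tl)\rtimes\pi$ of $G_L(\emptyset)$, and $\Theta$ is equivariant for $\theta$. The stabilizer in $G_L(\emptyset)$ of a vertex $a$ consists of the elements $(a\gamma(a)^{-1},\gamma)$, so it lies in $G_0$. The automorphism $\theta$ takes it to the stabilizer of $\Theta(a)$. By hypothesis $h(a)\in S$ if and only if $h(\Theta a)\in T$. So $\theta(\mathcal N_S)=\mathcal N_T$, and $G_0/\mathcal N_S\cong G_0/\mathcal N_T$.
\end{proof}

\begin{proof} (Proposition~\ref{prop:comm}).
Conjugation by a generator of $A_\tl$ is an automorphism of $G_L(\emptyset)$ that takes $\mathcal N_S$ to $\mathcal N_{S+1}$. Inverting all generators of $A_\tl$ gives an automorphism that takes $\mathcal N_S$ to $\mathcal N_{-S}$. This deals with $T=\pm S+c$. For (1) it remains to treat $T=uS+m\zz$, where $S$ has period $m\geq1$. Give each vertex of $L$ its own colour. For $0\leq t<m$ let $f_i(t)$ be the least non-negative residue of $ut$ modulo $m$, and apply Lemma~\ref{lem:colour}.

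For (2), let
\[S=3\nn\cup(3\zz+1),\qquad T=3\nn\cup(3\zz-1).\]
Use two colours, and put $f_i(3j+\epsilon)=3j-\epsilon$ for $\epsilon\in\{0,\pm1\}$. Then $f_1(t_1)+f_2(t_2)$ is congruent to $-(t_1+t_2)$ modulo~3, and it equals $t_1+t_2$ when this is divisible by~3. So Lemma~\ref{lem:colour} applies. Both sets have density $2/3$ at $+\infty$ and $1/3$ at $-\infty$, so an affine equivalence would have to be a translation $T=S+c$. The behaviour at $-\infty$ gives $c\equiv1$ modulo 3, while the behaviour at $+\infty$ gives $c\equiv2$.
\end{proof}

\section{Admissible complexes and groups of type $FP$}\label{sec:examples}

Przytycki and \'Swi\c{a}tkowski~\cite{ps} showed that every closed 3-manifold has a flag triangulation satisfying (A1). Its vertex stars are balls and its vertex links are 2-spheres, so it is admissible with $k=3$.

In dimension two we use a subdivision $K^*$ of a simplicial 2-complex $K$ due to Dranishnikov. Each edge $a_ia_j$ receives a midpoint $m_{ij}$. Each triangle $a_1a_2a_3$ receives a central triangle $b_1b_2b_3$, and $b_i$ is joined to $a_i$ and to the two midpoints next to $a_i$. The complex $K^*$ is flag and has no induced 4-cycle; see~\cite[Proposition~2.1]{dran} and~\cite[Section~2]{ps}.

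\begin{proposition}\label{prop:examples}
Every finite connected 2-complex is homotopy equivalent to an admissible 2-complex.
\end{proposition}

\begin{proof}
By~\cite[Section~6]{ufp}, the complex is homotopy equivalent to a simplicial 2-complex in which vertex links are connected and every edge lies in a triangle. Along each edge that lies in only one triangle, attach a triangulated dunce hat by one of its edges. The dunce hat is contractible, has connected links and has no free edge. So the resulting complex $K_0$ has the same homotopy type, its links are connected, and it satisfies (A2). These properties are preserved by subdivision. Let $K$ be the barycentric subdivision of $K_0$, and put $L=K^*$. Then (A1) and (A2) hold.

The following proof of (A3) applies equally to the universal covers. Deleting a vertex does not disconnect $K$, since links are connected. Each edge $xy$ of $K$ has an end, say $y$, that is not a vertex of $K_0$. The link of $y$ is a hexagon or a complete bipartite graph $K_{2,j}$ with $j\geq2$, so $\link(y)-x$ is connected. It meets every component of $\link(x)-y$. Hence deleting both $x$ and $y$ does not disconnect $K$.

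Now delete a vertex star from $K^*$. The star contains either one vertex of $K$ or two adjacent ones, and it contains the midpoint of an edge of $K$ only if it contains an end of that edge. So the surviving vertices of $K$ lie in one component. Every surviving midpoint is adjacent to one of them. If $b_i$ survives and $a_i$ does not, then the centre of the star is a neighbour of $a_i$ outside the triangle $a_1a_2a_3$, and so one of the two midpoints adjacent to $b_i$ survives. This proves (A3).

To arrange (A4), first cut each triangle of $K_0$ into $j^2$ congruent triangles. The valences in $L$ are then bounded by some $k$ independent of $j$, while the length of a shortest essential loop tends to infinity with $j$.
\end{proof}

\begin{proof} (Corollary~\ref{cor:fp}).
Start with the presentation complex of Higman's group, which is acyclic, aspherical and not simply-connected~\cite[Section~2]{ufp}. Form $K_0$ as above. Here (A4) is automatic, so we may subdivide $K_0$ as we please before forming $K$ and $L$. The groups $G_L(S)$ are of type $FP$ by~\cite{ufp}. If $S$ and $T$ are infinite subsets of $\nn$ containing 0, the only isometry of $\zz$ that can take $S$ to $T$ is the identity. So the groups are pairwise non-quasi-isometric by Theorem~\ref{thm:main}.

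We choose the subdivision as follows. Cut each triangle of $K_0$ into seven, in the pattern of an octahedron with one face removed. Then subdivide the interiors of the central triangles so that their corners all have different valences. Now each edge either lies in exactly two triangles, or lies in triangles whose opposite vertices have distinct valences. So an automorphism of this complex or of its universal cover that fixes a triangle pointwise fixes the neighbouring triangles too, and is trivial.

This property passes to $K$, since an automorphism fixing a triangle pointwise preserves the three types of barycentre. It passes to $L=K^*$, since the $b_i$ are the only vertices of valence five, and so every automorphism comes from one of $K$. The same applies to the universal covers.

Fix $S$ as in the statement. Let $A\supseteq G_L(S)$ be the group of automorphisms of $X$ that preserve heights and permute the standard lines. Suppose that an element of $A$ fixes a vertex $v$ and fixes a triangle of $L_v$ pointwise. Then it fixes $L_v$, so it fixes each neighbour $w$ of $v$ and a triangle of $L_w$. By induction it is trivial. Thus the stabilizer in $A$ of a vertex of $\Gamma$ acts faithfully on the finite set of cylinders containing that vertex. So $A$ acts properly on $\Gamma$, and $G_L(S)$ has finite index in $A$.

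By Theorem~\ref{thm:rigid} and its proof, each quasi-isometry of $\Gamma$ is close to an element of $A$, with a bound that depends only on its constants. This element is unique. Indeed, if $F$ is a flat whose class is an edge $e$, the functions $u_P$ that are unbounded on $F\cap\Gamma$ are those with $P\in e$. So an element of $A$ at bounded distance from the identity preserves every edge of $E$. It therefore fixes every cylinder, and hence every vertex of $X$.

Now let $H$ be a finitely generated group quasi-isometric to $G_L(S)$. The left translations of $H$ give quasi-isometries of $\Gamma$ with uniform constants, and so define a homomorphism $H\rightarrow A$. The resulting action on $\Gamma$ is proper and cocompact. Hence the kernel is finite and the image has finite index in $A$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bb} M. Bestvina and N. Brady, Morse theory and finiteness properties of groups, Invent. Math. 129 (1997), 445--470.

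\bibitem{bks} M. Bestvina, B. Kleiner and M. Sageev, The asymptotic geometry of right-angled Artin groups, I, Geom. Topol. 12 (2008), 1653--1699.

\bibitem{bhb} B. H. Bowditch, Continuously many quasiisometry classes of 2-generator groups, Comment. Math. Helv. 73 (1998), 232--236.

\bibitem{bh} M. R. Bridson and A. Haefliger, {\sl Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{dran} A. N. Dranishnikov, Boundaries of Coxeter groups and simplicial complexes with given links, J. Pure Appl. Algebra 137 (1999), 139--151.

\bibitem{huang} J. Huang, Quasi-isometric classification of right-angled Artin groups, I: the finite out case, Geom. Topol. 21 (2017), 3467--3537.

\bibitem{hs} D. Hume and A. Sisto, Groups with no coarse embeddings into hyperbolic groups, New York J. Math. 23 (2017), 1657--1670.

\bibitem{js} T. Januszkiewicz and J. \'Swi\c{a}tkowski, Commensurability of graph products, Algebr. Geom. Topol. 1 (2001), 587--603.

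\bibitem{kk} S.-h. Kim and T. Koberda, Embedability between right-angled Artin groups, Geom. Topol. 17 (2013), 493--530.

\bibitem{krop} R. P. Kropholler, Constructing groups of type $FP_2$ over fields but not over the integers, arXiv:2102.13509.

\bibitem{kls} R. P. Kropholler, I. J. Leary and I. Soroko, Uncountably many quasi-isometry classes of groups of type $FP$, Amer. J. Math. 142 (2020), 1931--1944.

\bibitem{ufp} I. J. Leary, Uncountably many groups of type $FP$, Proc. London Math. Soc. 117 (2018), 246--276.

\bibitem{mow} A. Minasyan, D. Osin and S. Witzel, Quasi-isometric diversity of marked groups, J. Topol. 14 (2021), 488--503.

\bibitem{ps} P. Przytycki and J. \'Swi\c{a}tkowski, Flag-no-square triangulations and Gromov boundaries in dimension 3, Groups Geom. Dyn. 3 (2009), 453--468.

\bibitem{vankov} V. Vankov, Large profinite genus and extensions in Bestvina-Brady groups, arXiv:2610.32775.

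\bibitem{whitney} H. Whitney, 2-isomorphic graphs, Amer. J. Math. 55 (1933), 245--254.

\bibitem{wise} D. T. Wise, {\sl From riches to raags: 3-manifolds, right-angled Artin groups, and cubical geometry}, CBMS Regional Conference Series 117, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
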